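# Simulated annealing colors sparse random graphs up to the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Markov random fields on the local limits of sparse random graphs, including Erdős–Rényi graphs, random regular graphs and random formulas. We prove that every such field without reconstruction is a weak limit of factors of i.i.d. labels. The approximating factors come from a bounded number of rounds of simulated annealing, and on finite graphs their output has, up to an arbitrarily small error, at least the Bethe entropy. We deduce that the antiferromagnetic Potts model can be sampled in linear time, with small specific relative entropy, up to its reconstruction threshold. We also obtain a linear time algorithm for $q$-coloring random graphs of average degree up to $q(\log q+\log\log q+1-\log 2-o(1))$.

## 1. Introduction

Suppose we are handed a large sparse graph and asked to color its vertices so that the colored neighborhoods have prescribed statistics. Finding a proper coloring, a large independent set or a typical configuration of a spin system are instances of this task.

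The number of solutions, averaged over a random graph, is well understood. Doku-Amponsah and Mörters [10] studied the large deviations of the empirical neighborhood measure of colored random graphs, with statistical mechanics on random graphs as one of their goals. Bordenave and Caputo [8] treated neighborhoods of any depth. Such annealed results do not tell us whether a given graph has the required colorings, or how to find one. Our aim is to answer both questions throughout the regime in which the problem is predicted to be easy.

The natural statistics to prescribe are those of a Markov random field on the limiting tree. One says that *reconstruction* is possible if the colors far from the root retain information about the color of the root. Mézard and Montanari [23] identified the reconstruction threshold with the dynamical glass transition. Krzakala, Montanari, Ricci-Tersenghi, Semerjian and Zdeborová [19] identified it with the clustering of the solution space, and predicted that Markov chain sampling is possible up to this point. Achlioptas and Coja-Oghlan [1] related clustering to the failure of known algorithms.

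Montanari and Semerjian [24] connected reconstruction with the relaxation time of a dynamics started in equilibrium. The difficulty for an algorithm is to reach equilibrium in the first place. Proper $q$-colorings of Erdős–Rényi graphs were sampled by Efthymiou [11] for average degree $c<(1-\varepsilon)q$, whereas the reconstruction threshold is near $c=q\log q$. Nam, Sly and Zhang [25] showed that the free Ising measure on a regular tree of large degree is a factor of i.i.d. labels up to a constant multiple of its threshold. For dense spin glasses, see [12, 15].

The main result of this paper, Theorem 2.1, is that the absence of reconstruction alone suffices for a local algorithm to succeed. We assume no symmetry, monotonicity or uniqueness of the Gibbs measure, and the degrees need not be large. As far as we know, no earlier result reaches the reconstruction threshold for general fields.

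The proof uses a tree version of the annealed entropy [9, 8, 4] as a Lyapunov function. That free energy is monotone under Glauber dynamics goes back to Holley [14], and to Shriver [28] for free groups. That small dissipation implies local stationarity was exploited in [21]. A locally stationary law gives an approximate fixed point of belief propagation, that is, a critical point of the Bethe functional [30]. The new step, Lemma 4.4, shows that a local algorithm cannot produce a nontrivial critical point close to the trivial one. Deviations of small amplitude are excluded by a spectral argument. Deviations of large amplitude live on an almost hyperfinite set, where the Bethe functional is convex.

## 2. Statement of the results

Graphs may carry marks from a countable set on their vertices and oriented edges. We write $B_r(v)$ for the ball of radius $r$ and $\partial B_r(v)$ for the set of vertices at distance exactly $r$. We omit $v$ when it is the root $o$. Finite graphs *converge locally* to a random rooted tree $(T,o)$ if, for every $r$, the empirical law of their $r$-balls converges to the law of $B_r$.

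We call $T$ *admissible* if it is the local limit, in probability, of random graphs on $n$ vertices such that, for a constant $C$ and all $j$,

$$\mathbb P\{\text{$j$ given edges are all present}\}\le (C/n)^j. \tag{2.1}$$

This covers Erdős–Rényi graphs, the colored random graphs of [10], random regular graphs and the factor graphs of random $k$-SAT formulas. An admissible tree has finite mean degree. It satisfies the *mass transport principle* $\mathbb E\sum_vf(T,o,v)=\mathbb E\sum_vf(T,v,o)$, also after i.i.d. labels are added [3]. A rule is *equivariant* if it is measurable, commutes with isomorphisms and does not use the root.

Fix a finite color set $\mathcal X$. We write $H$ for entropy, $\mathrm{KL}$ for relative entropy, $\|\cdot\|$ for the $\ell^1$-norm of a signed measure, and $\mu_W$ for the marginal of $\mu$ on a vertex set $W$.

A *Markov field* $\nu$ on $T$ is given by an equivariant choice of laws $\pi_v$ on $\mathcal X$ for the vertices, and laws $\pi_{uv}$ with marginals $\pi_u,\pi_v$ for the edges. Let $\mathcal X_v$ be the support of $\pi_v$, and put $\psi_{uv}=\pi_{uv}/(\pi_u\otimes\pi_v)$ on $\mathcal X_u\times\mathcal X_v$. Given $T$, the law of the colors on a finite subtree $W$ is

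$$\nu_W(\sigma)=\prod_{v\in W}\pi_v(\sigma_v)\prod_{uv\subset W}\psi_{uv}(\sigma_u,\sigma_v).$$

The field has *no reconstruction* if

$$\varrho_r(\nu):=\mathbb E\,\big\|\nu_{\{o\}\cup\partial B_r}-\pi_o\otimes\nu_{\partial B_r}\big\|\longrightarrow0\qquad\text{as }r\to\infty .$$

Its *Bethe entropy* is

$$s(\nu)=\mathbb E\Big[H(\pi_o)-\tfrac12\sum_{u\sim o}\mathrm{KL}(\pi_{ou},\pi_o\otimes\pi_u)\Big].$$

A *local algorithm* gives the vertices i.i.d. labels and determines the color of each vertex from the labelled ball of a fixed radius around it.

**Theorem 2.1.** *Suppose that $T$ is admissible and $\nu$ is a Markov field on $T$ with no reconstruction. For every $r$ and $\varepsilon>0$ there is a local algorithm with the following properties.*

(a) *When it is run on $T$, the conditional law $\hat\mu$ of its output given $T$ satisfies $\mathbb E\|\hat\mu_{B_r}-\nu_{B_r}\|\le\varepsilon$.*

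(b) *When it is run on any finite graphs $G_n$ converging locally to $T$, the law $\hat\mu_n$ of its output satisfies $\liminf_n H(\hat\mu_n)/|G_n|\ge s(\nu)-\varepsilon$.*

**Remark 1.** By Chebyshev's inequality, the empirical law of the colored $r$-balls of $G_n$ converges in probability to the law produced on $T$. The graphs $G_n$ need not be random. The algorithm takes a bounded number of arithmetic operations per vertex.

**Remark 2.** On a regular tree, no Markov chain beyond the Kesten–Stigum bound is a weak limit of factors of i.i.d. labels [5, 22]. The theorem is therefore sharp whenever that bound is the reconstruction threshold, as for the Ising model [7]. We do not prove a general converse. Nor do we obtain exact factors, sampling in total variation, or an explicit dependence of the radius on $\varepsilon$.

**Remark 3.** Constraints on several variables are included. For random $k$-SAT, color each clause by the satisfying assignment of its variables. A solution of the belief propagation equations that is a function of the tree then defines a Markov field. If it has no reconstruction, the algorithm satisfies all but $\varepsilon n$ clauses. According to [19], this is the case below the clustering threshold.

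Our first corollary says that an Erdős–Rényi graph can be colored to look like the colored random graph of [10]. Recall that the empirical neighborhood measure records the color of a vertex and its number of neighbors of each color.

**Corollary 2.2.** *Let $\pi$ be a positive law on $\mathcal X$ and $C\ge0$ a symmetric kernel with $\sum_yC(x,y)\pi(y)=c>0$ for all $x$. Suppose that the chain with transition probabilities $C(x,y)\pi(y)/c$ has no reconstruction on the Poisson$(c)$ Galton–Watson tree. For every $\varepsilon>0$, a local algorithm colors $G(n,c/n)$ so that, with probability tending to one, the empirical neighborhood measure is within $\varepsilon$ of*

$$(x,\ell)\mapsto\pi(x)\prod_ye^{-C(x,y)\pi(y)}\frac{(C(x,y)\pi(y))^{\ell(y)}}{\ell(y)!}.$$

*Moreover, with probability tending to one, the entropy per vertex of the output given the graph is at least*

$$H(\pi)-\tfrac12\sum_{x,y}\pi(x)\pi(y)C(x,y)\log\frac{C(x,y)}c-\varepsilon .$$

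Apart from $\varepsilon$, this is the annealed exponent for the color measure $\pi$ and the pair measure $C\pi\otimes\pi$ given by [10, Theorem 2.3(b)].

In the next two corollaries, $G_n$ is either $G(n,c/n)$ or a uniform $c$-regular graph.

**Corollary 2.3.** *Let $0<\beta<\infty$, and let $\mu_{G_n}$ be the law on $q$-colorings proportional to $\exp(-\beta\,\sharp\{\text{monochromatic edges}\})$. Suppose that the free Potts measure on the limiting tree has no reconstruction. For every $\varepsilon>0$ there is a local algorithm with $\mathrm{KL}(\hat\mu_n,\mu_{G_n})\le\varepsilon n$ with probability tending to one. On regular graphs it is ordinary heat-bath annealing from a uniformly random coloring.*

**Corollary 2.4.** (a) *Let $\eta>0$, let $q$ be sufficiently large, and let*

$$c\le q(\log q+\log\log q+1-\log2-\eta).$$

*Then a linear time algorithm finds a proper $q$-coloring of $G_n$ with probability tending to one.*

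(b) *For all large $d$, every graph of maximal degree $d$ and sufficiently large girth has independence ratio at least*

$$(\log d+\log\log d-\log\log\log d-2)/d.$$

The doubly logarithmic terms are absent from the classical bounds [2, 27, 20]. The leading term in (b) cannot be improved by local algorithms [26].

Theorem 2.1 rests on two results. Call a vertex *frozen* if $|\mathcal X_v|=1$, and let $\rho(u,v)$ be the maximal correlation of $\sigma_u$ and $\sigma_v$ given $T$. A Markov field is *stable* if there are constants $\Delta,A<\infty$ and $\theta,\kappa\in(0,1)$ such that almost surely:

- every vertex that is not frozen has degree at most $\Delta$;
- $\pi_v\ge\theta$ on $\mathcal X_v$, and $\psi_{uv}\ge\theta$ on $\mathcal X_u\times\mathcal X_v$;
- $\sum_{v\in\partial B_j(u)}\rho(u,v)^2\le A\kappa^j$ for all $u$ and $j$.

**Theorem 2.5.** *If $\nu$ has no reconstruction, then for every $r$ and $\varepsilon>0$ there is a stable field $\nu'$ with no reconstruction such that $\mathbb E\|\nu'_{B_r}-\nu_{B_r}\|\le\varepsilon$ and $s(\nu')\ge s(\nu)-\varepsilon$.*

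We now describe the algorithm for a stable field. Edges at frozen vertices have $\psi=1$ and are ignored. For $t\in[0,1]$ put $\psi^t=1+t(\psi-1)$. Let $\nu^t$ be the Markov field with vertex laws $\pi_v$ and edge laws $\pi^t_{uv}=\psi^t_{uv}\,\pi_u\otimes\pi_v$.

*Calibrated annealing with $N$ rounds* starts from independent colors $\sigma_v\sim\pi_v$. In round $j$ every vertex tosses a fair coin. Let $A_j$ be the set of vertices that show heads while all their neighbors show tails. Each $v\in A_j$ draws a new color from

$$q_v(x\mid\sigma)\ \propto\ \pi_v(x)\,e^{\lambda_v(x)}\prod_{u\sim v}\psi^{t}_{vu}(x,\sigma_u),\qquad t=j/N. \tag{2.2}$$

Let $\mu_j$ be the law of the coloring after round $j$, given the tree and the coins. The field $\lambda_v$ is chosen so that the $\mu_{j-1}$-mean of $q_v(\cdot\mid\sigma)$ equals $\pi_v$. Thus every $\mu_j$ has vertex marginals $\pi_v$.

Such a field exists and is unique up to an additive constant. It is the minimizer of the convex function

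$$\lambda\mapsto\mu_{j-1}\Big(\log\sum_x\pi_v(x)e^{\lambda(x)}\prod_{u\sim v}\psi^t_{vu}(x,\sigma_u)\Big)-\pi_v(\lambda),$$

which is strictly convex and coercive modulo constants. Since $\theta\le\psi^t\le1/\theta$, the calibration equation gives $e^{\lambda_v(x)-\lambda_v(y)}\le\theta^{-2\Delta}$. Computing $\lambda_v$ involves only a ball of radius $N+1$. In models with full color symmetry, $\lambda_v=0$.

Define the energy and the work in round $j$ by

$$U_t(\mu)=\tfrac12\,\mathbb E\sum_{u\sim o}\mu(\log\psi^t_{ou}),\qquad w_j=U_{(j-1)/N}(\mu_{j-1})-U_{j/N}(\mu_{j-1}).$$

**Theorem 2.6.** *Suppose that $T$ is admissible and $\nu$ is stable with no reconstruction. Then, as $N\to\infty$,*

$$\mathbb E\|(\mu_N)_{B_r}-\nu_{B_r}\|\to0\quad\text{for every }r,\qquad\text{and}\qquad\sum_{j=1}^N|w_j|\to0 .$$

Section 3 contains the proof of Theorem 2.5. In Section 4 we prove the coercivity estimate for the Bethe functional, and in Section 5 we combine it with entropy dissipation to prove Theorem 2.6. Theorem 2.1 and the corollaries are derived in Section 6.

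## 3. Proof of Theorem 2.5 by linear estimation

The next lemma is a uniform version of the Kesten–Stigum bound [18]. We reveal only a sparse set of boundary colors, as in [16].

**Lemma 3.1.** *Let $\nu$ be a Markov field on a tree with degrees at most $\Delta$. Suppose that $\ell\ge1$ and $\alpha\in(0,1)$ satisfy, for all $v$ and $f$,*

$$\operatorname{Var}\mathbb E\big[f(\sigma_v)\mid\sigma_{\partial B_\ell(v)}\big]\le\alpha\operatorname{Var}f(\sigma_v). \tag{3.1}$$

*Then $\sum_{v\in\partial B_j(u)}\rho(u,v)^2\le|\mathcal X|\Delta^\ell(1+\Delta\alpha)^j$ for all $u$ and $j$.*

*Proof.* Root the tree at $u$. Reveal each color at depth $j$ independently with probability $\alpha'=\alpha\Delta^{-\ell}$. Let $Y_w$ be the data revealed at $w$ and its descendants. Write $L_w$ for the space of centered functions in $L^2(\pi_w)$, and $P_{wv}:L_v\to L_w$ for conditional expectation. Its norm is $\rho(w,v)$.

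Define a positive operator $J_w$ on $L_w$ by $\langle f,J_wf\rangle=\operatorname{Var}\mathbb E[f(\sigma_w)\mid Y_w]$. At depth $j$ we have $J_w=\alpha'I$. Moreover $J_w\le\alpha I$ for every $w$. This follows from (3.1) if $w$ is at least $\ell$ levels above depth $j$. Otherwise it holds because $Y_w$ is empty with probability at least $1-\alpha$.

Fix $w$ at depth less than $j$, and $f\in L_w$. For each child $v$ put

$$X_v=\mathbb E[f(\sigma_w)\mid Y_v],\qquad J'_v=P_{wv}J_vP_{wv}^*,\qquad a_v=\operatorname{Var}X_v=\langle f,J'_vf\rangle .$$

The $X_v$ are conditionally independent given $\sigma_w$, with conditional means $J'_vf$. Hence, for $v\ne v'$,

$$\operatorname{Cov}(X_v,X_{v'})=\langle J'_vf,J'_{v'}f\rangle\le\alpha\sqrt{a_va_{v'}} .$$

The sum $X=\sum_vX_v$ therefore has variance at most $(1+\Delta\alpha)\sum a_v$, while its covariance with $f(\sigma_w)$ is $\sum a_v$. By Cauchy–Schwarz,

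$$J_w\ge(1+\Delta\alpha)^{-1}\sum_vP_{wv}J_vP_{wv}^* .$$

Iterating gives $\alpha I\ge\alpha'(1+\Delta\alpha)^{-j}\sum_{v\in\partial B_j(u)}P_{uv}P_{uv}^*$. Taking traces completes the proof. ∎

The field $\nu^t$ can be sampled by cutting each edge independently with probability $1-t$ and using independent restrictions of $\nu$ on the clusters. Consequently

$$\varrho_r(\nu^t)\le\varrho_r(\nu), \tag{3.2}$$

and maximal correlations at distance $j$ are multiplied by $t^j$.

*Proof of Theorem 2.5.* Choose $t<1$ close to one, $\Delta$ large and $\theta$ small. Then choose $\alpha$ with $t^2(1+\Delta\alpha)<1$, and finally choose $\ell$ large. Freeze, at a fixed color, every vertex $v$ that has degree above $\Delta$, has a color with $0<\pi_v(x)<\theta$, or violates (3.1). Since $\varrho_\ell(\nu)\to0$, the root is affected with arbitrarily small probability. By mass transport, the same is true of $B_r$.

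On the components of the remaining vertices let $\nu'$ consist of independent restrictions of $\nu^t$. The restrictions of $\nu$ to these components satisfy (3.1), so $\nu'$ is stable by Lemma 3.1. It has no reconstruction by (3.2), and it is as close to $\nu$ on $B_r$ as we wish.

By convexity, the edge terms subtracted in $s(\nu)$ do not increase. The vertex term decreases by at most $\log|\mathcal X|$ times the probability of freezing the root. ∎

## 4. A coercivity estimate for the Bethe functional

In Sections 4 and 5 the field $\nu$ is stable and $T$ is admissible. We delete the edges at frozen vertices, so that neighbors and balls refer to a forest with degrees at most $\Delta$.

The *environment* $\omega$ consists of $T$ and the coins. The further i.i.d. labels used to draw colors are called *seeds*. A random field is *local* if it is equivariant and its value at $v$ depends only on $\omega$ and on the seeds within a fixed distance of $v$. For such a field $\delta$ we put

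$$\|\delta\|_2^2=\mathbb E|\delta_o|^2,\qquad\bar\delta=\mathbb E[\delta\mid\omega],$$

where $|\cdot|$ is the Euclidean norm. Constants are uniform in $t\in[0,1]$, and $K$ may change from line to line.

All kernels (2.2) are bounded below by some $b_0>0$, and we may assume $b_0\le\theta$. We consider fields $b=(b_v)$ of laws on $\mathcal X_v$ whose entries are at least $b_0$, and we write $b=\pi+\delta$.

### 4.1. Finitely supported perturbations

Define $f_v(b_v)=\mathrm{KL}(b_v,\pi_v)$ and

$$f_{uv}(b_u,b_v)=\min_\beta\mathrm{KL}(\beta,\pi^t_{uv})-f_u(b_u)-f_v(b_v),$$

where $\beta$ runs over the couplings of $b_u$ and $b_v$. The minimizer is the unique coupling of the form $\psi^t_{uv}(x,y)h(x)h'(y)$. By the implicit function theorem and compactness, this minimizer and the functions $f_v,f_{uv}$ are smooth, with uniformly bounded derivatives of each order. The functions $f_v,f_{uv}$ and their gradients vanish at $b=\pi$.

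The *Bethe functional* is the formal sum $\Phi=\sum_vf_v+\sum_{uv}f_{uv}$. Its gradient $\nabla_v\Phi(b)$, taken in the space of vectors with sum zero, is a Lipschitz function of $(b_u:u\in B_1(v))$. Put

$$g_v=\langle\delta_v,\nabla f_v\rangle,\qquad g_{uv}=\langle(\delta_u,\delta_v),\nabla f_{uv}\rangle,\qquad G_v(\delta)=g_v+\tfrac12\sum_{u\sim v}g_{uv},$$

with the gradients evaluated at $\pi+\delta$. These functions vanish to second order at $\delta=0$. For an equivariant field, mass transport gives

$$\mathbb G(\delta):=\mathbb E\,G_o(\delta)=\mathbb E\,\langle\delta_o,\nabla_o\Phi(\pi+\delta)\rangle. \tag{4.1}$$

**Lemma 4.1.** (a) *There is $c_0>0$ such that $\sum_vG_v(\delta)\ge c_0\sum_v|\delta_v|^2$ for all finitely supported $\delta$.*

(b) *Suppose that a law on the colorings of $B_1(o)$ is proportional to $\nu^t_{B_1}(\sigma)\exp\sum_v\lambda'_v(\sigma_v)$ and has vertex marginals $b$. Then $\nabla_o\Phi(b)=\lambda'_o$, up to an additive constant.*

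*Proof.* Let $W$ be a finite subtree, and let $\Phi_W$ be the sum over its vertices and edges. Among laws with given edge marginals, the Markov law has the largest entropy. Therefore

$$\Phi_W(b)=\min\{\mathrm{KL}(\mu,\nu^t_W):\ \mu\text{ has vertex marginals }b\}.$$

In particular $\Phi_W$ is convex. In (b), the given law minimizes $\mathrm{KL}(\mu,\nu^t_{B_1})-\sum_v\mu(\lambda'_v)$. So $b$ minimizes $\Phi_{B_1}(b)-\sum_v\langle\lambda'_v,b_v\rangle$, which proves (b).

For (a), we may work in one component of the forest. Let $W$ contain the support of $\delta$ and its neighbors. Convexity gives

$$\sum_vG_v(\delta)=\langle\delta,\nabla\Phi_W(\pi+\delta)\rangle\ge\Phi_W(\pi+\delta).$$

Root $W$. Let $v'$ denote the parent of $v$, and $P_{v'v}$ the transition matrix of $\nu^t$. Put $\xi_v=\delta_v-\delta_{v'}P_{v'v}$, with $\xi=\delta$ at the root. The chain rule, convexity of relative entropy and Pinsker's inequality give

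$$\Phi_W(\pi+\delta)\ge\tfrac12\sum_v|\xi_v|^2 .$$

On the other hand, $\delta_v=\sum_u\xi_uP_{uv}$, where $u$ runs over $v$ and its ancestors. Each $\xi_u$ has sum zero, so $|\xi_uP_{uv}|\le\theta^{-1/2}\rho(u,v)|\xi_u|$. Grouping the ancestors by their distance from $v$ and using Minkowski's inequality,

$$\Big(\sum_v|\delta_v|^2\Big)^{1/2}\le\theta^{-1/2}\sum_{j\ge0}(A\kappa^j)^{1/2}\Big(\sum_u|\xi_u|^2\Big)^{1/2}.$$

This proves (a). ∎

### 4.2. Two properties of factors

A *factor set* is an equivariant set of vertices depending on $T$ and on i.i.d. labels. The first property is a version of the fragmentation of small subgraphs of sparse random graphs [17].

**Lemma 4.2.** *For every $\alpha\in(0,1)$ there is $p>0$ with the following property. Let $S$ be a factor set of non-frozen vertices with $\mathbb P\{o\in S\}\le p$. Then there is a factor set $S'\subset S$ with $\mathbb P\{o\in S'\}\le3\alpha\,\mathbb P\{o\in S\}$ such that all components of $S\setminus S'$ are finite.*

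*Proof.* Consider graphs satisfying (2.1), and put $j=\lceil(1+\alpha)k\rceil$. For $k/n$ small, the probability that some $k$ vertices span at least $j$ edges is at most

$$\binom nk\binom{k(k-1)/2}{j}\Big(\frac Cn\Big)^j\le\Big[e\,(eC/2)^{1+\alpha}(k/n)^\alpha\Big]^k. \tag{4.2}$$

For small $p$, the sum of these bounds over $1\le k\le2pn$ tends to zero. Approximate a factor set by a rule of finite radius, apply that rule to the finite graphs, and let $n\to\infty$. It follows that every factor set $S$ as in the statement satisfies

$$\mathbb E\big[\mathbf 1_{o\in S}\deg_S(o)\big]\le2(1+\alpha)\,\mathbb P\{o\in S\}.$$

Apply this to the union $S_\infty$ of the bi-infinite paths in $S$, which has minimal degree at least two. The root is a branch point of $S_\infty$ with probability at most $2\alpha\,\mathbb P\{o\in S\}$. After these branch points are removed, every component of $S$ has at most two ends. Removing each vertex of $S$ independently with probability $\alpha$ then leaves only finite components. ∎

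The second property is a form of the spectral bound for factors [5]. Let $Q_v$ be the quadratic part of $G_v$ at zero.

**Lemma 4.3.** *Every bounded local field $\delta$ of vectors with sum zero satisfies*

$$\mathbb E\,Q_o(\delta)\ge c_0\|\delta\|_2^2-K\|\bar\delta\|_2^2 .$$

*Proof.* By rescaling in Lemma 4.1(a), we have $\sum_vQ_v(\xi)\ge c_0\sum_v|\xi_v|^2$ for finitely supported $\xi$.

Given $\omega$, write the Hoeffding decomposition $\delta=\bar\delta+\sum_I\xi^I$, indexed by the nonempty finite sets $I$ of seeds. Each $\xi^I$ is finitely supported, because $\delta$ is local. Put $Q'_v(\xi)=Q_v(\xi)-c_0|\xi_v|^2$. By orthogonality, followed by mass transport in which the contribution of $I$ is spread equally over its elements,

$$\mathbb E\,Q'_o(\delta)-\mathbb E\,Q'_o(\bar\delta)=\mathbb E\sum_IQ'_o(\xi^I)=\mathbb E\sum_{I\ni o}\frac1{|I|}\sum_vQ'_v(\xi^I)\ge0 .$$

Finally, $|\mathbb E\,Q'_o(\bar\delta)|\le K\|\bar\delta\|_2^2$. ∎

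### 4.3. Local perturbations

**Lemma 4.4 (Coercivity).** *There are $\varepsilon_0>0$ and $K<\infty$ such that every local field $b=\pi+\delta$ with $\|\delta\|_2\le\varepsilon_0$ satisfies*

$$\mathbb G(\delta)\ge\tfrac12c_0\|\delta\|_2^2-K\|\bar\delta\|_2^2 .$$

*Proof.* Fix a small $\alpha>0$. In this proof $K$ does not depend on $\alpha$. By the pigeonhole principle there is $\eta\in\{\alpha^j:1\le j\le\lceil1/\alpha\rceil\}$ with

$$\mathbb E\big[|\delta_o|^2;\ \alpha\eta<|\delta_o|\le\eta\big]\le\alpha\|\delta\|_2^2 .$$

Split $\delta=\delta^++\delta^0+\delta^-$ according to whether $|\delta_v|$ lies in $(\eta,\infty)$, in $(\alpha\eta,\eta]$ or in $[0,\alpha\eta]$.

The functions $g_v,g_{uv}$ vanish to second order and have bounded second derivatives. Hence

$$|\mathbb G(\zeta)-\mathbb G(\zeta')|\le K(\|\zeta\|_2+\|\zeta'\|_2)\|\zeta-\zeta'\|_2, \tag{4.3}$$

and $|g_{uv}(x,y)-g_{uv}(x,0)-g_{uv}(0,y)|\le K|x||y|$. We use (4.3) to discard $\delta^0$. We use the second bound on edges that join the supports of $\delta^+$ and $\delta^-$, where $|\delta^-_v|\le\alpha|\delta^+_u|$. This gives

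$$\mathbb G(\delta)\ge\mathbb G(\delta^+)+\mathbb G(\delta^-)-K\sqrt\alpha\,\|\delta\|_2^2. \tag{4.4}$$

*Large amplitudes.* The support $S$ of $\delta^+$ satisfies $\mathbb P\{o\in S\}\le\|\delta\|_2^2/\eta^2$. If $\varepsilon_0$ is small enough in terms of $\alpha$, then Lemma 4.2, applied with $\alpha\eta^2$ in place of $\alpha$, gives a set $S'$ with $\mathbb P\{o\in S'\}\le3\alpha\|\delta\|_2^2$.

The field $\zeta=\delta\mathbf 1_{S\setminus S'}$ is supported on finite components, and no two of them are adjacent. Apply Lemma 4.1(a) to each component and average by mass transport. We obtain $\mathbb G(\zeta)\ge c_0\|\zeta\|_2^2$. Since $\|\zeta-\delta^+\|_2^2\le K\alpha\|\delta\|_2^2$, inequality (4.3) yields

$$\mathbb G(\delta^+)\ge c_0\|\delta^+\|_2^2-K\sqrt\alpha\,\|\delta\|_2^2. \tag{4.5}$$

*Small amplitudes.* Put $m=\mathbb E[\delta^-\mid\omega]$. Then $|m_o|\le\alpha\eta$ and $\|m\|_2\le\|\delta\|_2$. Therefore

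$$\|m\|_2^2=\mathbb E\langle m_o,\bar\delta_o-\delta^0_o-\delta^+_o\rangle\le\tfrac12\|m\|_2^2+\tfrac12\|\bar\delta\|_2^2+(\sqrt\alpha+\alpha)\|\delta\|_2^2 .$$

Taylor's theorem and Lemma 4.3 now give

$$\mathbb G(\delta^-)\ge\mathbb E\,Q_o(\delta^-)-K\alpha\|\delta\|_2^2\ge c_0\|\delta^-\|_2^2-K\|\bar\delta\|_2^2-K\sqrt\alpha\,\|\delta\|_2^2. \tag{4.6}$$

We have $\|\delta^+\|_2^2+\|\delta^-\|_2^2\ge(1-\alpha)\|\delta\|_2^2$. The lemma follows from (4.4)–(4.6) when $\alpha$ is small. ∎

## 5. Proof of Theorem 2.6 by entropy dissipation

A *process* $\mu$ is the conditional law, given $\omega$, of a local coloring with vertex marginals $\pi_v$. For finite vertex sets, $\mathsf H$ and $\mathsf I$ denote the entropy and mutual information of their colors under $\mu$. These are functions of $\omega$.

### 5.1. The Lyapunov function

For $r\ge1$ put $E_r(u,v)=B_r(u)\cap B_r(v)$, and define

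$$F_r(\mu)=\mathbb E\Big[\mathsf H(B_r)-\tfrac12\sum_{u\sim o}\mathsf H(E_r(o,u))\Big],\qquad F_0(\mu)=\mathbb E\Big[\mathsf H(o)-\tfrac12\sum_{u\sim o}\mathsf I(o;u)\Big].$$

For $r\ge1$ we have $E_{r+1}(o,u)=B_r(o)\cup B_r(u)$. The chain rule and mass transport give

$$F_r-F_{r+1}=\mathbb E\Big[\sum_{u\sim o}\mathsf H(B_r(u)\mid B_r)-\mathsf H(B_{r+1}\mid B_r)\Big]+\tfrac12\,\mathbb E\sum_{u\sim o}\mathsf I\big(B_r(o);B_r(u)\mid E_r(o,u)\big). \tag{5.1}$$

For $r=0$ the same identity holds without the last term. Both terms are nonnegative, so $\Sigma(\mu)=\lim_rF_r(\mu)$ exists. We define the *deficit*

$$\mathcal D_t(\mu)=\mathbb E\,H(\pi_o)-\Sigma(\mu)-U_t(\mu)=\big(F_0(\mu)-\Sigma(\mu)\big)+\tfrac12\,\mathbb E\sum_{u\sim o}\mathrm{KL}(\mu_{ou},\pi^t_{ou}). \tag{5.2}$$

It is nonnegative, and $\mathcal D_0(\mu_0)=0$.

**Lemma 5.1.** *For every $r$ there is $K_r$ such that $\mathbb E\|\mu_{B_r}-\nu^t_{B_r}\|\le K_r\sqrt{\mathcal D_t(\mu)}$.*

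*Proof.* Suppose that $Y_1,\dots,Y_k$ are conditionally independent given $W$ under $\nu^t$. Put $\tau=\sum_i\mathsf H(Y_i\mid W)-\mathsf H(\bigcup_iY_i\mid W)$. Pinsker's inequality and the triangle inequality give

$$\big\|(\mu-\nu^t)_{W\cup Y_1\cup\dots\cup Y_k}\big\|\le\sqrt{2\tau}+3\sum_i\big\|(\mu-\nu^t)_{W\cup Y_i}\big\| .$$

The last term of (5.2) controls the distance on the edges $E_1(o,u)$. The first term of (5.1), with the displayed inequality, lets us pass from the sets $E_{r+1}$ to $B_{r+1}$. The second term lets us pass from the balls $B_r$ to $E_{r+1}$. Each of these terms is at most $\mathcal D_t(\mu)$, so the claim follows by induction. ∎

To follow $\Sigma$ through an update we need more flexible neighborhoods. Let $S=(S_v)$ be an equivariant, $\omega$-measurable family of connected sets of uniformly bounded diameter with $v\in S_v$. Define the *bags* $\mathcal B(u)=\{v:u\in S_v\}$ and put

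$$F(S,\mu)=\mathbb E\Big[\mathsf H(\mathcal B(o))-\tfrac12\sum_{u\sim o}\mathsf H(\mathcal B(o)\cap\mathcal B(u))\Big].$$

The choice $S_v=B_r(v)$ gives $F_r$.

**Lemma 5.2.** *If $S_v\subset S'_v$ for all $v$, then $F(S',\mu)\le F(S,\mu)$.*

*Proof.* Order the pairs $(v,u)$ with $u\in S'_v\setminus S_v$ by the distance between $v$ and $u$, breaking ties with auxiliary i.i.d. labels. Insert $v$ into the bag of $u$ in this order. Each bag receives finitely many insertions.

At the time of an insertion, exactly one neighbor of $u$ has $v$ in its bag, namely the neighbor $u'$ in the direction of $v$. So one bag and one intersection of adjacent bags change. The difference of the two entropy increments, computed with the current bags, is

$$\mathsf H(v\mid\mathcal B(u))-\mathsf H(v\mid\mathcal B(u)\cap\mathcal B(u'))\le0. \tag{5.3}$$

By mass transport, $F(S',\mu)-F(S,\mu)$ is the expected sum of these differences over the insertions at $u=o$. ∎

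**Lemma 5.3.** *Let $A$ be an equivariant, $\omega$-measurable independent set. Let $\mu'$ arise from $\mu$ by updating $A$ with the kernels (2.2), calibrated for $\mu$. Then, for every $R\ge1$,*

$$\mathcal D_t(\mu)-\mathcal D_t(\mu')\ge\mathbb E\Big[\mathbf 1_{o\in A}\ \mu\Big(\mathrm{KL}\big(\mu(\sigma_o\in\cdot\mid\sigma_{B_R\setminus A}),\,q_o(\cdot\mid\sigma)\big)\Big)\Big],$$

*provided that $\mathcal D_t(\mu)<\infty$.*

*Proof.* Let $r>R$. For $v\notin A$ put $S_v=S'_v=B_r(v)$. For $v\in A$ put $S_v=\{v\}$ and $S'_v=B_{r-1}(v)$.

Consider the passage from $S$ to $S'$ under $\mu'$. When $v\in A$ is inserted, all its neighbors lie in both conditioning sets of (5.3). Given these neighbors, its color is independent of all other colors. So every difference (5.3) vanishes, and Lemma 5.2 gives

$$F_{r-1}(\mu')\ge F(S',\mu')=F(S,\mu'),\qquad F(S,\mu)\ge F_r(\mu).$$

In the family $S$, a vertex of $A$ belongs to its own bag only. The laws $\mu$ and $\mu'$ agree off $A$. Hence

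$$F_{r-1}(\mu')-F_r(\mu)\ge\mathbb E\Big[\mathbf 1_{o\in A}\big(-\mu'(\log q_o)-\mathsf H(o\mid B_r\setminus A)\big)\Big],$$

where $q_o$ stands for $q_o(\sigma_o\mid\sigma)$.

The laws $\mu$ and $\mu'$ have the same marginal at $o$, by calibration. When $o\in A$, they also have the same joint marginal on the neighbors of $o$. Thus the terms $\log\pi_o$, $\lambda_o$ and the normalization in (2.2) cancel, and mass transport gives

$$U_t(\mu')-U_t(\mu)=\mathbb E\big[\mathbf 1_{o\in A}\big(\mu'(\log q_o)-\mu(\log q_o)\big)\big]. \tag{5.4}$$

Add the last two displays, use $\mathsf H(o\mid B_r\setminus A)\le\mathsf H(o\mid B_R\setminus A)$, and let $r\to\infty$. ∎

### 5.2. Nearly stationary processes

Given $\mu$ and $t$, let $\lambda$ be the calibrated field. For a finite set $W$, let $\gamma_W$ be the Gibbs kernel that resamples $W$ given its complement, with vertex weights $\pi_ve^{\lambda_v}$ and edge weights $\psi^t$. Thus $\gamma_{\{v\}}$ is the update (2.2). Put

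$$\iota_R(\mu,t)=\mathbb E\,\big\|(\mu-\mu\gamma_{\{o\}})_{B_R}\big\|,\qquad e(\mu,t)=\mathbb E\sum_{u\sim o}\|\mu_{ou}-\pi^t_{ou}\| .$$

The quantity $\iota_R$ is nondecreasing in $R$.

**Lemma 5.4.** *There is $\varepsilon_1>0$ with the following property. For every $\varepsilon>0$ there are $R$ and $\varepsilon'>0$ such that $\mathcal D_t(\mu)\le\varepsilon_1$ and $\iota_R(\mu,t)\le\varepsilon'$ together imply $e(\mu,t)\le\varepsilon$.*

*Proof.* By (3.2) and Lemma 5.1 we can fix $r_0$, and then $\varepsilon_1$, such that $\mathcal D_t(\mu)\le\varepsilon_1$ implies

$$\mathbb E\,\big\|\mu_{\{o\}\cup\partial B_{r_0+1}}-\pi_o\otimes\mu_{\partial B_{r_0+1}}\big\|\le\tfrac12\varepsilon_0^2. \tag{5.5}$$

Consider a sequence of pairs $(\mu,t)$ with $\mathcal D_t(\mu)\le\varepsilon_1$, along which $\iota_R\to0$ for every $R$. It suffices to prove that $e(\mu,t)\to0$. Below, $o(1)$ refers to this sequence with all radii fixed.

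*Step 1: approximate Gibbs property.* For every $R$,

$$\mathbb E\,\big\|(\mu-\mu\gamma_{B_R})_{B_{R+1}}\big\|=o(1). \tag{5.6}$$

Indeed, let $\Pi$ be the product, in some order, of the kernels $\gamma_{\{v\}}$ for $v\in B_R$. By the triangle inequality and mass transport, $\mathbb E\|(\mu-\mu\Pi)_{B_{R+1}}\|=o(1)$. For each boundary condition, $\Pi$ has entries bounded below in terms of $R$, and its invariant law is $\gamma_{B_R}$. Doeblin's contraction estimate gives (5.6).

*Step 2: an approximate critical point.* Let $b^r_v$ be the law of the color of $v$ under $\gamma_{B_r(v)}(\cdot\mid\sigma)$, where $\sigma$ is the coloring with law $\mu$. This is a local field with entries at least $b_0$.

Under $\mu\gamma_{B_R}$, the kernels $\gamma_W$ with $W\subset B_R$ are conditional expectations, and they are nested when the sets are nested. By (5.6), the resulting orthogonality relations hold under $\mu$ up to $o(1)$. In particular,

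$$\|b^r-\pi\|_2^2-\|b^{r'}-\pi\|_2^2=\|b^r-b^{r'}\|_2^2+o(1)\qquad(r\le r'),$$

and $\|\bar b^r-\pi\|_2=o(1)$. By (5.5), $\|b^{r_0}-\pi\|_2^2\le\frac12\varepsilon_0^2+o(1)$. Given a large integer $L$, we can therefore choose $r\in[r_0,r_0+2L]$ with

$$\|b^r-b^{r+2}\|_2^2\le K/L+o(1),\qquad\|b^r-\pi\|_2^2\le\tfrac12\varepsilon_0^2+o(1).$$

For $u\in B_1(o)$ let $\beta_u$ be the law of the color of $u$ under $\gamma_{B_{r+1}(o)}(\cdot\mid\sigma)$. Since $B_r(u)\subset B_{r+1}(o)\subset B_{r+2}(u)$, orthogonality and mass transport give

$$\mathbb E\sum_{u\in B_1}|\beta_u-b^r_u|^2\le(\Delta+1)\|b^r-b^{r+2}\|_2^2+o(1)\le K/L+o(1). \tag{5.7}$$

Summing out the subtrees beyond $B_1(o)$ shows that the marginal of $\gamma_{B_{r+1}(o)}$ on $B_1(o)$ has the form in Lemma 4.1(b), with $\lambda'_o=\lambda_o$. Hence $\nabla_o\Phi(\beta)=\lambda_o$, up to an additive constant.

*Step 3: conclusion.* Put $\delta=b^r-\pi$. By (4.1), (5.7) and the Lipschitz property of $\nabla_o\Phi$,

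$$\mathbb G(\delta)\le\mathbb E\langle\delta_o,\lambda_o\rangle+KL^{-1/2}+o(1).$$

The field $\lambda$ is bounded and $\omega$-measurable, so $\mathbb E\langle\delta_o,\lambda_o\rangle=\mathbb E\langle\bar\delta_o,\lambda_o\rangle=o(1)$. Lemma 4.4 now gives $\|\delta\|_2^2\le KL^{-1/2}+o(1)$. By (5.7), the same bound holds for $\mathbb E\sum_{u\in B_1}|\beta_u-\pi_u|^2$.

The law of $(\sigma_o,\sigma_u)$ under $\gamma_{B_{r+1}(o)}$ is the minimizing coupling of $\beta_o$ and $\beta_u$ from Section 4.1. It is thus within $K(|\beta_o-\pi_o|+|\beta_u-\pi_u|)$ of $\pi^t_{ou}$. Averaging over the boundary condition and using (5.6), we find $e(\mu,t)\le KL^{-1/4}+o(1)$. Since $L$ is arbitrary, the proof is complete. ∎

### 5.3. Completion of the proof

Write $t_j=j/N$. The coins of round $j$ are independent of $\mu_{j-1}$ and of the fields calibrated from it. The event $A_j\cap B_R=\{o\}$ has probability at least $2^{-|B_R|}$. Lemma 5.3 and Pinsker's inequality therefore give, for a constant $p_R>0$,

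$$\mathcal D_{t_j}(\mu_j)\le\mathcal D_{t_j}(\mu_{j-1})-p_R\,\iota_R(\mu_{j-1},t_j)^2. \tag{5.8}$$

By the definition of $w_j$,

$$\mathcal D_{t_j}(\mu_{j-1})=\mathcal D_{t_{j-1}}(\mu_{j-1})+w_j. \tag{5.9}$$

The mean of $\partial_t\log\psi^t_{uv}$ under $\pi^t_{uv}$ equals $(\pi_u\otimes\pi_v)(\psi_{uv}-1)=0$. Hence

$$|w_j|\le\frac KN\Big(e(\mu_{j-1},t_j)+\frac1N\Big). \tag{5.10}$$

In particular $\sum_j|w_j|\le K$. Since the deficit is nonnegative and starts at zero, (5.8) and (5.9) imply

$$\sum_j\iota_R(\mu_{j-1},t_j)^2\le K/p_R .$$

Fix $\varepsilon>0$, and take $R$ and $\varepsilon'$ from Lemma 5.4. The number of rounds with $\iota_R(\mu_{j-1},t_j)>\varepsilon'$ is bounded independently of $N$.

Suppose that $\mathcal D_{t_i}(\mu_{i-1})\le\varepsilon_1$ for all $i<j$. Then Lemma 5.4 and (5.8)–(5.10) give

$$\mathcal D_{t_j}(\mu_{j-1})\le\sum_{i\le j}|w_i|\le K\varepsilon+K'/N,$$

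where $K'$ depends on $\varepsilon$ but not on $N$ or $j$. For small $\varepsilon$ and large $N$, the right-hand side is less than $\varepsilon_1$. By induction the bound then holds for all $j\le N$.

Letting $N\to\infty$ and then $\varepsilon\to0$, we obtain $\sum_j|w_j|\to0$ and $\mathcal D_1(\mu_N)\to0$. Lemma 5.1 now gives convergence on the balls of the forest. Different components of the forest are independent under both $\mu_N$ and $\nu$, and a ball of $T$ meets finitely many of them. So convergence also holds on the balls of $T$. This proves Theorem 2.6. ∎

## 6. Proof of Theorem 2.1 and the corollaries

### 6.1. Proof of Theorem 2.1

By Theorem 2.5 we may assume that $\nu$ is stable. Choose $N$ large as in Theorem 2.6.

The parameters $\mathcal X_v,\pi_v,\psi_{uv}$ may depend on the whole tree. Approximate them in probability by finite-valued functions of balls of a large radius, keeping the bounds $\Delta$, $\theta$ and $1/\theta$. Calibrated annealing is defined for the approximate parameters on any graph, since the definition does not require consistent edge marginals. It is a local algorithm.

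For fixed $N$, the law of the output on a ball, the energies and the terms $w_j$ depend continuously on finitely many nearby parameters. A sufficiently fine approximation therefore changes them as little as we wish. Averaging over the coins gives (a).

For (b), run the algorithm on $G_n$ and condition on the coins. Consider the quantity

$$H(\mu)+\sum_{uv}\mu(\log\psi^t_{uv}).$$

It does not decrease when an independent set $A$ is updated. Indeed, the entropy changes by at least

$$\sum_{v\in A}\big[-\mu'(\log q_v)-H_\mu(\sigma_v\mid\sigma_{\partial B_1(v)})\big].$$

As in (5.4), the energy changes by $\sum_{v\in A}[\mu'(\log q_v)-\mu(\log q_v)]$. The total is a sum of relative entropies.

The quantity starts at $\sum_vH(\pi_v)$, so it can decrease only through the changes of $t$. These changes and the final energy are sums of bounded local terms. Local convergence gives, up to the approximation error,

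$$\liminf_n\frac{H(\hat\mu_n)}{|G_n|}\ge\mathbb E\,H(\pi_o)-\sum_jw_j-U_1(\mu_N).$$

Here we also used that conditioning on the coins can only lower the entropy. By Theorem 2.6, the right-hand side tends to $\mathbb E\,H(\pi_o)-U_1(\nu)=s(\nu)$ as $N\to\infty$. ∎

### 6.2. Proof of Corollary 2.2

Apply Theorem 2.1 to the Poisson$(c)$ Galton–Watson tree, with $\pi_v=\pi$ and $\pi_{uv}(x,y)=\pi(x)C(x,y)\pi(y)/c$. By Poisson thinning, the color and the neighborhood of the root have the stated law. The stated entropy is $s(\nu)-\varepsilon$. ∎

### 6.3. Proof of Corollary 2.3

Put $z=1-(1-e^{-\beta})/q$. The free Potts field has uniform marginals and $\psi(x,y)=e^{-\beta\mathbf 1\{x=y\}}/z$. If $p$ is the probability that an edge is monochromatic, then

$$s(\nu)-\tfrac c2\beta p=\log q+\tfrac c2\log z .$$

Let $Z_n$ be the partition function and $m$ the number of edges. A first moment calculation gives $\mathbb E[Z_n\mid m]\le e^{o(n)}q^nz^m$ whenever $m=O(n)$.

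For Erdős–Rényi graphs this holds because at least a fraction $1/q-o(1)$ of all vertex pairs is monochromatic. For regular graphs, a coloring with color frequencies $a$ has edge frequencies $p'$ with probability at most $\exp(-m\,\mathrm{KL}(p',a\otimes a)+O(\log n))$. The Gibbs variational inequality and $\sum_xa(x)^2\ge1/q$ then give the bound.

Hence $\frac1n\log Z_n\le\log q+\frac c2\log z+o(1)$ with probability tending to one. Now insert Theorem 2.1 into the identity

$$\mathrm{KL}(\hat\mu_n,\mu_{G_n})=\log Z_n-H(\hat\mu_n)+\beta\,\hat\mu_n(\sharp\{\text{monochromatic edges}\}),$$

using uniform integrability of the degrees for the last term.

On the regular tree no vertex has to be frozen in Theorem 2.5, and $\lambda=0$ by symmetry. Each $\psi^t$ is a Potts interaction at a higher temperature. The algorithm is therefore ordinary heat-bath annealing. ∎

### 6.4. Proof of Corollary 2.4

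A local algorithm for the $d$-regular tree can be run on any graph of maximal degree $d$ after pendant trees are attached to the vertices of smaller degree. At vertices far from short cycles, its output has the same local law as on the tree.

(a) Sly [29] proved that uniform proper $k$-colorings of the $d$-regular tree have no reconstruction for

$$d\le k(\log k+\log\log k+1-\log2-o(1)).$$

For large $q$ this applies to $k=q-3$ and $d=\lfloor q(\log q+\log\log q+1-\log2-\eta/2)\rfloor$.

Set aside the vertices of $G_n$ with degree above $d$. In the regular case there are none. In the Erdős–Rényi case their proportion decays faster than any power of $q$. Color the remaining vertices with $q-3$ colors using Theorem 2.1. Then also set aside the endpoints of the monochromatic edges, whose proportion can be made arbitrarily small.

Apply (4.2) with $\alpha=1/2$ and $C=O(d)$. With probability tending to one, every nonempty set $W$ of at most $d^{-4}n$ vertices spans fewer than $\frac32|W|$ edges. So the vertices set aside induce a 2-degenerate graph. The three unused colors color it properly in linear time.

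(b) The invariant hard-core Markov chain on the $d$-regular tree with density $a$ has fugacity $a(1-a)^{d-1}/(1-2a)^d$. Bhatnagar, Sly and Tetali [6] proved that it has no reconstruction when the fugacity is below $(\log2-o(1))\log^2d/(2\log\log d)$. This includes the fugacity $\log^2d/(3\log\log d)$, for which

$$da=\log d+\log\log d-\log\log\log d-\log3+o(1).$$

Apply Theorem 2.1 and discard every occupied vertex that has an occupied neighbor. If the girth is large enough, each vertex belongs to the resulting independent set with probability arbitrarily close to $a$. Since $\log3<2$, the claim follows. ∎
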